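\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\uO}{\underline\Omega}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{rega}{Regularity Theorem A}
\newtheorem*{regb}{Regularity Theorem B}
\newtheorem*{nilp}{Nilpotence Theorem}
\newtheorem*{crit}{Regularity Criterion}
\theoremstyle{definition}
\newtheorem*{defs}{Definition}
\newtheorem*{rem}{Remark}

\begin{document}

\title{$K$-regularity of the Hardy algebra and the disc algebra}
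\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the algebra $H^\infty$ of bounded holomorphic functions and the disc algebra are $K$-regular: their algebraic $K$-groups, in every integer degree, do not change when polynomial variables are adjoined. The same holds for $H^\infty$ of a finite bordered Riemann surface. The proof rests on a tensor nilpotence theorem for complexes over $H^\infty$ with a universal exponent.
\end{abstract}

\maketitle

\section{Introduction}

A ring $R$ is called \emph{$K$-regular} if the maps
$$K_n(R)\to K_n(R[t_1,\dots,t_m])$$
are isomorphisms for all $n\in\Z$ and all $m$. By the theorems of Grothendieck, Bass--Heller--Swan and Quillen, regular noetherian rings have this property. For a $K$-regular ring, algebraic $K$-theory agrees with Weibel's homotopy $K$-theory $KH$.

The algebras of analysis are rarely noetherian, but many self-adjoint ones are $K$-regular. This holds for stable $C^*$-algebras~\cite{Ros} and for properly infinite ones~\cite{CP}. Rosenberg~\cite{Ros} discovered it for commutative $C^*$-algebras. Complete proofs in that case are due to Friedlander--Walker~\cite{FW} for polyhedra and to Corti\~nas--Thom~\cite{CT} in general, and Aoki~\cite{Ao} has extended the result to other coefficient fields. These proofs cut a space into small closed pieces and glue continuous functions along them. Holomorphic functions cannot be glued in this way.

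In this paper we settle the corresponding problem for the two basic Banach algebras of holomorphic functions. These are the Hardy algebra $H^\infty=H^\infty(\D)$ of the open unit disc $\D$, and the disc algebra $A(\D)=H^\infty\cap C(\overline\D)$.

A partial answer for $H^\infty$ is classical. McVoy and Rubel~\cite{MR} proved that it is coherent, and it is in fact regular coherent. D\'evissage then shows that Bass' groups
$$NK_n(R)=\operatorname{coker}(K_n(R)\to K_n(R[t]))$$
vanish for $R=H^\infty$ and $n\geq1$ (see~\cite{Wal,Sw}). However, invariance of $K_n$ in $m$ variables involves all the groups $NK_n,\dots,NK_{n-m+1}$~\cite{CHWW}. Even $K_0$-regularity therefore requires vanishing in every negative degree. In negative degrees the familiar theorems on noetherian abelian categories fail for general ones, as Neeman~\cite{Nee} and Efimov~\cite{Ef} have shown. The disc algebra is not coherent~\cite{MR}, so d\'evissage does not apply to it at all. To our knowledge, neither algebra was known to be $K_0$-regular.

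By a \emph{finite bordered Riemann surface} we mean the interior of a compact connected Riemann surface with non-empty boundary. The disc is an example.

\begin{rega}
For every finite bordered Riemann surface $X$ the algebra $H^\infty(X)$ is $K$-regular.
\end{rega}

\begin{regb}
The disc algebra $A(\D)$ is $K$-regular.
\end{regb}

In particular, finitely generated projective modules over polynomial rings over these algebras are stably free. We do not address whether they are free. Nor do we treat algebras in several complex variables.

The passage from positive to negative degrees has an analytic part and an algebraic part. The analytic part extends Wolff's theorem on ideals of $H^\infty$ to complexes. For a complex $P$ of free $H^\infty$-modules and $w\in\D$, write $P(w)$ for the complex of vector spaces obtained by evaluation at $w$.

\begin{nilp}
Let $P$ be a bounded above chain complex of finitely generated free $H^\infty$-modules, and let $a\in P_0$ be a cycle. Suppose that the cycles $a(w)\in P(w)$, $w\in\D$, are boundaries of uniformly bounded chains. Then $a^{\otimes8}$ is a boundary in $P^{\otimes8}$.
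\end{nilp}

What matters is that the exponent does not depend on $P$. We say that a ring has \emph{finite nilpotence index} if a statement of this kind holds for it, with valuation rings in place of points. The precise definition is in Section~\ref{secnil}. The algebraic part is as follows.

\begin{crit}
Let $R$ be a commutative $\C$-algebra of finite nilpotence index. If $NK_n(R)=0$ for all large $n$, then $R$ is $K$-regular.
\end{crit}

The closest earlier result is due to Corti\~nas, Haesemeyer, Walker and Weibel~\cite{CHWW}. They show that $NK_n(R)=0$ implies $K_n$-regularity when $R$ is essentially of finite type over a field of infinite transcendence degree over $\Q$. We use their description of $NK_*$, and the idea of exploiting transcendental constants is also theirs. Here nilpotence of the Kodaira--Spencer class takes the place of the finite type hypothesis. Tensor nilpotence theorems without a uniform exponent go back to Hopkins, Neeman and Thomason (see~\cite{Th}). Uniform exponents are the theme of the theory of descendability~\cite{Mat,BS}.

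All rings below are commutative and unital, and $K$-theory is non-connective. Complexes are graded homologically. The unit circle is denoted by $\T$.

\subsubsection*{Organization of the paper}
Section~\ref{prel} collects the facts on $K$-theory and differential forms that we need. The Nilpotence Theorem is proved in Section~\ref{secnil} and the Regularity Criterion in Section~\ref{seccrit}. They are combined in Section~\ref{secA} to give Regularity Theorem~A. In Section~\ref{secB} we deduce Regularity Theorem~B from it by approximation and excision, and we list some consequences.

\section{Preliminaries}\label{prel}

\subsection{Nil groups}
The functors $NK_n$ commute with filtered colimits. A ring is \emph{regular coherent} if every finitely presented module has a finite resolution by finitely generated projective modules.

\begin{thm}[Waldhausen~\cite{Wal}; see also~\cite{Sw}]\label{wald}
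If $R$ is regular coherent, then $NK_n(R)=0$ for $n\geq1$.
\end{thm}

An ideal $I\subset R$ is \emph{Tor-unital} if the map $R/I\otimes^L_RR/I\to R/I$ is a quasi-isomorphism.

\begin{thm}\label{mv}
Let $R\to S$ be a ring homomorphism.
\begin{enumerate}
\item (Suslin--Wodzicki~\cite{SW}; for this form see Tamme~\cite{Tam}.) If a Tor-unital ideal $I\subset R$ is mapped isomorphically onto an ideal of $S$, then there is an exact sequence
$$NK_{n+1}(S/I)\to NK_n(R)\to NK_n(S)\oplus NK_n(R/I).$$
\item (Karoubi; see Thomason--Trobaugh~\cite[\S7]{TT}.) If $s\in R$ is a non-zero-divisor in $R$ and in $S$, and $R/sR\to S/sS$ is an isomorphism, then there is an exact sequence
$$NK_n(R)\to NK_n(S)\oplus NK_n(R[1/s])\to NK_n(S[1/s]).$$
\end{enumerate}
\end{thm}

The references give Mayer--Vietoris sequences for $K$-theory. They imply those for $NK$, because both hypotheses are inherited by $R[t]\to S[t]$.

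\subsection{Differential forms}
Let $F$ be a finitely generated field of characteristic zero and $R$ an $F$-algebra. We write $\LL^p_{R/F}$ for the $p$th derived exterior power of the cotangent complex. If $R$ is essentially of finite type, we put
$$\uO^p_{R/F}=R\Gamma_{\mathrm{cdh}}(\Spec R,\Omega^p_{/F}).$$
For arbitrary $R$ we take the colimit over finitely generated subalgebras. By~\cite[Theorem~2.4]{CHW}, $\uO^p$ is the cdh-fibrant replacement of $\LL^p$. Define $\cF^p_{R/F}$ by the triangle
$$\cF^p_{R/F}\to\LL^p_{R/F}\to\uO^p_{R/F}.$$
All three complexes are zero for $p<0$. Since $\uO^p$ has no homology in positive degrees,
\begin{equation}\label{inj}
H_j(\cF^p_{R/F})\to H_j(\LL^p_{R/F})\ \text{ is injective for } j\geq0.
\end{equation}
The Hochschild complex of $R$ over $F$ is $\bigoplus_p\LL^p_{R/F}[p]$. In this notation, \cite[Proposition~4.1 and Theorem~0.1]{CHWW} read as follows.

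\begin{thm}[Corti\~nas--Haesemeyer--Walker--Weibel]\label{chww}
For every $\Q$-algebra $R$ and every $n\in\Z$,
$$NK_{n+1}(R)\cong\bigoplus_{j+p=n}H_j(\cF^p_{R/\Q})\otimes_\Q t\Q[t].$$
Moreover, $R$ is $K$-regular if and only if $NK_n(R)=0$ for all $n$.
\end{thm}

We also use Zariski's local uniformization theorem~\cite{Zar}: a valuation ring containing $F$ is a filtered union of smooth $F$-subalgebras.

\subsection{The Kodaira--Spencer class}
Let $F'=F(z)$ with $z$ transcendental, and let $B$ be a finitely generated $F'$-algebra. Represent $\LL^1_{B/F'}$ by a complex $L$ of finitely generated free $B$-modules in degrees $\geq0$. The transitivity triangle
$$B\,dz\to\LL^1_{B/F}\to L\xrightarrow{\kappa_B}B[1]$$
defines the \emph{Kodaira--Spencer class} $\kappa_B$, which is natural in $B$. Thus $\LL^1_{B/F}$ is represented by $B\,dz\oplus L$, with the differential twisted by $\kappa_B$. Its $p$th exterior power is $(dz\wedge\Lambda^{p-1}L)\oplus\Lambda^pL$, with the differential twisted by contraction with $\kappa_B$. This gives natural triangles
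\begin{equation}\label{trans}
\LL^{p-1}_{B/F'}\xrightarrow{dz}\LL^p_{B/F}\to\LL^p_{B/F'}\xrightarrow{\kappa}\LL^{p-1}_{B/F'}[1].
\end{equation}
Up to sign, the $N$-fold iterate of the contraction $\kappa$ is the composite
\begin{equation}\label{iter}
\Lambda^{p+N}L\to L^{\otimes N}\otimes\Lambda^pL\xrightarrow{\kappa_B^{\otimes N}\otimes1}\Lambda^pL[N],
\end{equation}
where the first arrow is comultiplication.

Apply cdh-fibrant replacement to~\eqref{trans} and pass to filtered colimits. For every $F'$-algebra $R$ we get exact sequences
\begin{equation}\label{les}
H_{j+1}(\cF^{p+1}_{R/F'})\xrightarrow{\kappa}H_j(\cF^p_{R/F'})\xrightarrow{dz}H_j(\cF^{p+1}_{R/F})\to H_j(\cF^{p+1}_{R/F'}),
\end{equation}
compatible with those for $\LL$.

\begin{lem}\label{ksval}
For every homomorphism $B\to V$ to a valuation ring, the composite $L\xrightarrow{\kappa_B}B[1]\to V[1]$ is null-homotopic.
\end{lem}

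\begin{proof}
The homomorphism factors through a smooth $F'$-algebra $S$. By naturality the composite factors through $\kappa_S\in\Ext^1_S(\Omega^1_{S/F'},S)=0$.
\end{proof}

\section{The Nilpotence Theorem}\label{secnil}

Let $P$ and $a$ be as in the Nilpotence Theorem. Write $P_j=M_j\otimes_\C H^\infty$, where the $M_j$ are finite dimensional Hermitian spaces. The differential $d$ is then a bounded holomorphic matrix function in each degree. It acts pointwise on arbitrary functions from $\D$ to $M_j$, and likewise for tensor powers. Put
$$W=M_0\oplus\Hom(M_1,M_0),\qquad f=(a,d|_{P_1}):\D\to W.$$
The map $f$ is bounded and holomorphic.

The proof has two steps. We first pass to a tensor power in order to make the bounding chains smooth. We then pass to a further power in order to make them holomorphic.

\begin{lem}\label{smooth}
There is a map $\eta:W\to(M^{\otimes4})_1$ of class $C^2$ such that $d(\eta\circ f)=a^{\otimes4}$ on $\D$.
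\end{lem}

\begin{proof}
For $y=(\alpha,\delta)\in W$ and $\xi\in M_1$ put $e(y,\xi)=\alpha-\delta\xi$. By hypothesis there is a bounded family $\xi_x\in M_1$, indexed by $x\in f(\D)$, with $e(x,\xi_x)=0$. The maps $e(-,\xi_x)$ are linear and uniformly bounded, so
\begin{equation}\label{lip}
|e(y,\xi_x)|\leq C|y-x|.
\end{equation}

Identify $W$ with $\mathbb R^{2n}$. Choose a smooth function $\varphi$ with compact support such that $\sum_{\nu\in\Z^{2n}}\varphi(y-\nu)=1$. For $j\geq0$ put $\varphi_{j,\nu}(y)=\varphi(2^jy-\nu)$. Let $S_j$ be the finite set of those $\nu$ for which the support of $\varphi_{j,\nu}$ meets $f(\D)$. For $\nu\in S_j$ pick a point $x$ in this intersection and put $\xi_{j,\nu}=\xi_x$. Define smooth maps on $W$ by
$$\theta_j(y)=\sum_{\nu\in S_j}\varphi_{j,\nu}(y)\,\xi_{j,\nu},\qquad
e_j(y)=\sum_{\nu\in S_j}\varphi_{j,\nu}(y)\,e(y,\xi_{j,\nu}).$$
The supports of the $\varphi_{j,\nu}$ have diameter $O(2^{-j})$ and bounded overlap. By~\eqref{lip}, the derivatives of order $k\leq2$ satisfy
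\begin{equation}\label{est}
|D^k\theta_j|\leq C\,2^{jk},\qquad|D^ke_j|\leq C\,2^{j(k-1)},
\end{equation}
with $C$ independent of $j$. We also put $\theta_{-1}=0$ and $e_{-1}(\alpha,\delta)=\alpha$.

On $f(\D)$ we have $\sum_{\nu\in S_j}\varphi_{j,\nu}=1$. Hence
$$e_j\circ f=a-d(\theta_j\circ f),\qquad j\geq-1.$$
In particular $e_j\circ f$ is a cycle of degree zero. Set
$$\eta_j=\sum_{i=0}^3e_{j+1}^{\otimes i}\otimes(\theta_{j+1}-\theta_j)\otimes e_j^{\otimes(3-i)}.$$
After composing with $f$ and applying $d$, this sum telescopes:
$$d(\eta_j\circ f)=(e_j\circ f)^{\otimes4}-(e_{j+1}\circ f)^{\otimes4}.$$
By~\eqref{est} we have $|D^k\eta_j|\leq C\,2^{j(k-3)}$ for $j\geq0$ and $k\leq2$. So the series $\eta=\sum_{j\geq-1}\eta_j$ defines a map of class $C^2$. Since $e_{-1}\circ f=a$ and $e_j\to0$, we obtain $d(\eta\circ f)=a^{\otimes4}$.
\end{proof}

For the second step we need the estimate from Wolff's proof of the corona theorem. It is the combination of Theorems VIII.1.2 and VI.3.4 of~\cite{Gar}.

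\begin{thm}[Wolff]\label{wolff}
Let $\phi$ be a holomorphic $\C^n$-valued map and $\beta$ a function of class $C^1$, both defined near $\overline\D$. Suppose that on $\D$
$$|\phi|\leq C,\qquad|\beta|\leq C|\phi'|,\qquad|\partial\beta|\leq C|\phi'|^2.$$
Then there is $v\in C(\overline\D)\cap C^1(\D)$ such that $\bar\partial v=\beta$ on $\D$ and $\sup_\T|v|\leq C'$, where $C'$ depends only on $C$ and $n$.
\end{thm}

\begin{proof}[Proof of the Nilpotence Theorem]
Put $b=a^{\otimes4}$ and $g=\eta\circ f$, so that $dg=b$. For $r<1$ let the subscript $r$ denote the substitution $w\mapsto rw$. Since $d_r$ and $b_r$ are holomorphic, $d_r(\bar\partial g_r)=0$. Consider the function
$$\beta=\bar\partial g_r\otimes g_r$$
with values in the finite dimensional space $(M^{\otimes8})_2$. As $\bar\partial g_r$ has degree one,
\begin{equation}\label{dbeta}
d_r\beta=-\bar\partial g_r\otimes b_r.
\end{equation}
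The derivatives of $\eta$ of order at most two are bounded on $f(\D)$, and $f_r$ is holomorphic. The chain rule gives
$$|g_r|\leq C,\qquad|\partial g_r|+|\bar\partial g_r|\leq C|(f_r)'|,\qquad|\partial\bar\partial g_r|\leq C|(f_r)'|^2,$$
with $C$ independent of $r$. So Theorem~\ref{wolff} applies to the coordinates of $\beta$, with $\phi=f_r$. We obtain $v$ with $\bar\partial v=\beta$, bounded on $\T$ independently of $r$. Put
$$h^{(r)}=g_r\otimes b_r+d_rv.$$
Then $\bar\partial h^{(r)}=0$ by~\eqref{dbeta}, and $d_rh^{(r)}=b_r\otimes b_r$. By the maximum principle the holomorphic functions $h^{(r)}$ are uniformly bounded on $\D$. Along some sequence $r\to1$ they converge locally uniformly to an element $h\in(P^{\otimes8})_1$. It satisfies $dh=b\otimes b=a^{\otimes8}$.
\end{proof}

\begin{rem}
Take for $P$ the complex $(f_1,\dots,f_m):(H^\infty)^m\to H^\infty$ in degrees $1$ and $0$. The theorem then says that $|a|\leq\sum|f_i|$ implies $a^8\in(f_1,\dots,f_m)$. In this case Wolff obtained the exponent $3$, and Treil~\cite{Tr} showed that $2$ does not suffice. We have not tried to optimize the exponent $8$.
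\end{rem}

\begin{defs}
Let $P$ be a bounded above complex of finitely generated free modules over a ring $R$. A cycle $a\in P_0$ is \emph{valuatively trivial} if it is a boundary in $P\otimes_RV$ for every homomorphism $R\to V$ to a valuation ring. We say that $R$ has \emph{nilpotence index at most $N$} if $a^{\otimes N}$ is a boundary in $P^{\otimes N}$ for all such $P$ and all valuatively trivial $a$.
\end{defs}

\begin{cor}\label{index}
$H^\infty$ has nilpotence index at most $8$.
\end{cor}

\begin{proof}
Let $S$ be the ring of all bounded functions on the set $\D$. For $x,y\in S$ let $\chi$ be the characteristic function of the set $\{|x|\leq|y|\}$. Then $\chi x\in yS$ and $(1-\chi)y\in xS$. So in every local ring of $S$ divisibility is a total order. These local rings are reduced, and hence they are valuation rings.

A valuatively trivial cycle therefore bounds over every local ring of $S$, and so over $S$ itself. This is the hypothesis of the Nilpotence Theorem.
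\end{proof}

\section{The Regularity Criterion}\label{seccrit}

In this section $R$ is a $\C$-algebra of nilpotence index at most $N$. Choose algebraically independent numbers $z_1,z_2,\ldots\in\C$ and put
$$F_k=\Q(z_1,\dots,z_k),\qquad\cF^p_k=\cF^p_{R/F_k}.$$

\begin{lem}\label{ksnil}
For each extension $F_k\subset F_{k+1}$, every $p$ and every $j\geq0$, the map
$$\kappa^N:H_{j+N}(\cF^{p+N}_{k+1})\to H_j(\cF^p_{k+1})$$
is zero.
\end{lem}

\begin{proof}
By~\eqref{inj} it suffices to prove this with $\LL$ in place of $\cF$. A class in $H_{j+N}(\LL^{p+N}_{R/F_{k+1}})$ comes from a finitely generated $F_{k+1}$-subalgebra $B\subset R$. Let $L$ represent $\LL^1_{B/F_{k+1}}$ as in Section~\ref{prel}. Then
$$P=\Hom_B(L,R)[1]$$
is a bounded above complex of finitely generated free $R$-modules, and $\kappa_B$ defines a cycle $a\in P_0$. This cycle is valuatively trivial by Lemma~\ref{ksval}. Hence $a^{\otimes N}$ is a boundary in $P^{\otimes N}\cong\Hom_B(L^{\otimes N},R)[N]$. In other words, $\kappa_B^{\otimes N}$ becomes null-homotopic after tensoring with $R$.

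By~\eqref{iter}, the composite
$$\Lambda^{p+N}L\xrightarrow{\kappa^N}\Lambda^pL[N]\to(\Lambda^pL\otimes_BR)[N]$$
is null-homotopic. The map $\Lambda^pL\to\LL^p_{R/F_{k+1}}$ factors through $\Lambda^pL\otimes_BR$, so $\kappa^N$ kills the given class.
\end{proof}

The next proposition says that each transcendental constant improves a vanishing range by one.

\begin{prop}\label{step}
If $H_j(\cF^p_k)=0$ whenever $j+p\geq m$, then $H_j(\cF^p_{k+1})=0$ whenever $j+p\geq m-1$.
\end{prop}

\begin{proof}
Fix $j$ and $p\geq0$ with $j+p\geq m-1$. For $s\geq0$ put $G_s=H_{j+s}(\cF^{p+s}_{k+1})$. By hypothesis $H_{j+s}(\cF^{p+s+1}_k)=0$. It follows from~\eqref{les} that all maps in the tower
$$\cdots\xrightarrow{\kappa}G_2\xrightarrow{\kappa}G_1\xrightarrow{\kappa}G_0$$
are surjective. Choose $s$ with $j+s\geq0$. The map $G_{s+N}\to G_s$ is zero by Lemma~\ref{ksnil}. Thus $G_s=0$, and therefore $G_0=0$.
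\end{proof}

\begin{proof}[Proof of the Regularity Criterion]
By Theorem~\ref{chww} there is an $m$ such that $H_j(\cF^p_0)=0$ for $j+p\geq m$. By Proposition~\ref{step} and induction, $H_j(\cF^p_k)=0$ for $j+p\geq m-k$.

Now fix $j\in\Z$. If $k\geq m-j$, then $H_j(\cF^p_k)=0$ for every $p$. By~\eqref{les} the sequences
$$H_j(\cF^{p-1}_{l+1})\to H_j(\cF^p_l)\to H_j(\cF^p_{l+1})$$
are exact. Descending induction on $l$ gives $H_j(\cF^p_0)=0$ for every $p$. Since $j$ was arbitrary, $R$ is $K$-regular by Theorem~\ref{chww}.
\end{proof}

\section{Regularity Theorem A}\label{secA}

Let $X=\D/\Gamma$ be a finite bordered Riemann surface, where $\Gamma$ is the group of deck transformations. We identify $H^\infty(X)$ with the ring of $\Gamma$-invariant functions in $H^\infty$. The following consequence of the Beurling--Lax theorem is well known for the disc. We give the proof for completeness.

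\begin{lem}\label{coh}
The kernel of any matrix over $H^\infty(X)$ is a finitely generated free module. In particular $H^\infty(X)$ is regular coherent, and $K_0(H^\infty(X))=\Z$.
\end{lem}

\begin{proof}
Let $T$ be a matrix with $n$ columns. Its kernel $\mathcal M$ on $(H^2)^n$ is closed and invariant under the shift. By the Beurling--Lax theorem~\cite{Lax}, $\mathcal M=\Theta(H^2)^r$, where $\Theta$ is an $n\times r$ matrix over $H^\infty$ with $\Theta^*\Theta=1$ almost everywhere on $\T$. The matrix $\Theta$ is unique up to a constant unitary right factor. If $\Theta g$ is bounded, then so is $g$. Hence the columns of $\Theta$ form a basis of the kernel of $T$ on $(H^\infty)^n$.

Composition with $\gamma\in\Gamma$ is an automorphism of $(H^2)^n$ which preserves $\mathcal M$. So $\Theta\circ\gamma=\Theta\rho(\gamma)^{-1}$ for a unitary representation $\rho$ of $\Gamma$. The surface $X$ is relatively compact in an open Riemann surface $X'$ with the same fundamental group. The flat bundle on $X'$ defined by $\rho$ is holomorphically trivial, like every holomorphic vector bundle on an open Riemann surface~\cite[\S30]{Fo}. A trivialization yields a holomorphic map $\Phi:\D\to GL_r(\C)$ with $\Phi\circ\gamma=\rho(\gamma)\Phi$. Both $\Phi$ and $\Phi^{-1}$ are bounded, because $\rho$ is unitary and $X$ is relatively compact in $X'$.

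The columns of $\Theta\Phi$ form a $\Gamma$-invariant basis of the kernel over $H^\infty$. An invariant vector has invariant coordinates in this basis. So it is also a basis of the kernel over $H^\infty(X)$.
\end{proof}

\begin{proof}[Proof of Regularity Theorem A]
By a theorem of Forelli~\cite{For}, the inclusion $H^\infty(X)\subset H^\infty$ has an $H^\infty(X)$-linear retraction. A valuatively trivial cycle $a$ over $H^\infty(X)$ remains valuatively trivial over $H^\infty$. By Corollary~\ref{index} the cycle $a^{\otimes8}$ bounds over $H^\infty$. Applying the retraction to a bounding chain, we see that it bounds over $H^\infty(X)$. Thus $H^\infty(X)$ has nilpotence index at most $8$.

By Lemma~\ref{coh} and Theorem~\ref{wald}, $NK_n(H^\infty(X))=0$ for $n\geq1$. The Regularity Criterion now applies.
\end{proof}

\section{Regularity Theorem B}\label{secB}

\subsection{Quotients by roots}
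We first show that $K$-regularity survives division by an element together with all its roots.

\begin{prop}\label{roots}
Let $R$ be a $K$-regular $\Q$-algebra. Let $u\in R$ be a non-zero-divisor with a compatible system of roots $u^{1/n}$, $n\geq1$. Then $R/\bigcup_nu^{1/n}R$ is $K$-regular.
\end{prop}

\begin{proof}
Let $\Lambda$ be the monoid algebra $\Q[x^{1/n}:n\geq1]$ and let $\fm=\bigcup_nx^{1/n}\Lambda$. We regard $R$ as a $\Lambda$-algebra by $x^{1/n}\mapsto u^{1/n}$. The ideal $\fm$ is flat and idempotent, so it is Tor-unital, and $\Lambda/\fm=\Q$. For a $\Lambda$-algebra $S$ put $\bar S=S/\fm S$. All forms in this proof are taken over $\Q$.

If $x$ is a non-zero-divisor in $S$, then $\bar S=S\otimes^L_\Lambda\Q$. Hence $\fm S$ is Tor-unital and $\LL^1_{\bar S/S}=0$. It follows that
\begin{equation}\label{baseL}
\LL^p_S\otimes^L_\Lambda\Q\simeq\LL^p_{\bar S}.
\end{equation}
We claim that for every $\Lambda$-algebra $S$ the natural map
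\begin{equation}\label{baseO}
\uO^p_S\otimes^L_\Lambda\Q\to\uO^p_{\bar S}
\end{equation}
is a quasi-isomorphism. Both sides are defined on quasi-compact quasi-separated $\Lambda$-schemes, commute with filtered colimits of algebras, and satisfy cdh descent. The ring $\Lambda$ has valuative dimension one. Over a base of finite valuative dimension, a map of such functors is an equivalence as soon as it is one on henselian valuation rings (see~\cite[\S2.4]{EHIK} and~\cite{GK}).

So let $S$ be a henselian valuation ring. Then $\uO^p_S=\Omega^p_S=\LL^p_S$, because $S$ is a point of the cdh topology and a filtered union of smooth algebras. Suppose $x\neq0$ in $S$. The ideal $\fm S$ is radical, so $\bar S$ is zero or a henselian valuation ring, and~\eqref{baseO} is the map~\eqref{baseL}. Suppose $x=0$ in $S$. Then $\bar S=S$, and the claim follows from $\Q\otimes^L_\Lambda\Q=\Q$.

Taking $S=R$, we get $\cF^p_{\bar R}\simeq\cF^p_R\otimes^L_\Lambda\Q$. Now apply Theorem~\ref{chww} to $R$ and to $\bar R$.
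\end{proof}

\subsection{Functions with a null set of singularities}
Write $A=A(\D)$. Fix a non-empty closed set $E\subset\T$ of measure zero, and let $U$ be the convex set $\overline\D\setminus E$. We use the following notation:
\begin{itemize}
\item $A_E$ is the ring of bounded continuous functions on $U$ which are holomorphic on $\D$;
\item $\cO_E\subset A_E$ is the subring of functions which extend holomorphically to a neighbourhood of $U$;
\item $I_E\subset A$ is the ideal of functions vanishing on $E$.
\end{itemize}
Note that $I_E$ is also an ideal of $A_E$.

\begin{lem}\label{OE}
$\cO_E$ is $K$-regular.
\end{lem}

\begin{proof}
An element of $\cO_E$ is holomorphic and bounded on some bounded open set $G'\supset U$. The set $G=\{w:[0,w]\subset G'\}$ is open, contains $U$, and is star-shaped about $0$. So $\cO_E$ is the filtered union of the rings $H^\infty(G)$, where $G$ runs over the bounded star-shaped open neighbourhoods of $U$. Each of them is isomorphic to $H^\infty$ by the Riemann mapping theorem. The lemma follows from Regularity Theorem~A.
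\end{proof}

Arakelian's theorem~\cite{Ara} concerns a relatively closed subset $U$ of a plane domain $G$ such that the complement of $U$ in the one-point compactification of $G$ is connected and locally connected. It says that every function which is continuous on $U$ and holomorphic in its interior, bounded or not, is a uniform limit on $U$ of functions holomorphic on $G$. Our set $U$ satisfies the hypothesis with $G=\C\setminus E$, since the complement consists of $\{|w|>1\}$ and the ideal point.

\begin{lem}\label{approx}
\begin{enumerate}
\item If $s\in\cO_E$ has no zeros on $\T\setminus E$, then $\cO_E/s\cO_E\to A_E/sA_E$ is an isomorphism.
\item If $g\in A_E$ has no zeros on $\T\setminus E$, then $g$ is the product of an element of $\cO_E$ and a unit of $A_E$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $h\in A_E$ and $sh\in\cO_E$, then $h$ extends holomorphically across $\T\setminus E$. This proves injectivity.

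Let $f\in A_E$. The zeros of $s$ in $U$ lie in $\D$ and form a closed discrete subset of $\C\setminus E$. By the Mittag-Leffler theorem there is a meromorphic function $\mu$ on $\C\setminus E$ with the same poles and principal parts as $f/s$. By Arakelian's theorem there is a holomorphic function $\gamma$ on $\C\setminus E$ such that $h=f/s-\mu-\gamma$ is bounded on $U$. Then $h\in A_E$, and $f-sh=s(\mu+\gamma)$ lies in $\cO_E$.

(2) By the Weierstrass theorem there is a holomorphic function $b$ on $\C\setminus E$ with the same zeros as $g$, counted with multiplicity. Since $U$ is convex, $g/b=e^\phi$, where $\phi$ is continuous on $U$ and holomorphic on $\D$. Choose $\gamma$ holomorphic on $\C\setminus E$ with $\phi-\gamma$ bounded on $U$. Then $e^{\phi-\gamma}$ is a unit of $A_E$, and $g=(be^\gamma)e^{\phi-\gamma}$ is the required factorization.
\end{proof}

\begin{defs}
A \emph{Fatou function} for $E$ is an element $u\in I_E\cap\cO_E$ with $\re u>0$ on $U$. Its principal roots $u^{1/n}$ are again Fatou functions.
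\end{defs}

The next lemma is a variant of Fatou's classical construction of peak functions.

\begin{lem}\label{fatou}
For any $f_1,\dots,f_m\in I_E$ there is a Fatou function $u$ such that all $f_i/u$ lie in $I_E$.
\end{lem}

\begin{proof}
Since $E$ has measure zero, we can choose $\zeta_l\in E$ and $\delta_l>0$ with $\sum\delta_l<\infty$ such that each point of $E$ lies in infinitely many of the discs $|w-\zeta_l|<\delta_l$. The series
$$\psi_0(w)=1+\sum_l\frac{\delta_l}{1+\delta_l-\bar\zeta_lw}$$
converges normally near each point of $U$. Its $l$th term has positive real part on $\overline\D$, and real part at least $1/4$ at the points of $\overline\D$ in the $l$th disc. Hence $\re\psi_0(w)\to\infty$ as $w\in U$ approaches $E$. So $u_0=1/\psi_0$ is a Fatou function.

Put $\sigma=\sum|f_i|$. For $k\geq1$ choose $0<\epsilon_k\leq2^{-k}$ so small that $|\epsilon_k/(\epsilon_k+u_0)|\leq2^{-k}$ on the compact set $\{\sigma\geq2^{-k}\}\subset U$. The series
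$$\psi=1+\sum_k\frac{\epsilon_k}{\epsilon_k+u_0}$$
converges locally uniformly on the neighbourhood $\{\re u_0>0\}$ of $U$. Each term has positive real part and modulus at most $1$, and it tends to $1$ at $E$. So $u=1/\psi$ is a Fatou function. Finally,
$$|f_i/u|\leq\sigma\bigl(2+\log_2^+(1/\sigma)\bigr),$$
and the right hand side tends to zero at $E$.
\end{proof}

\begin{cor}\label{quot}
The ideal $I_E\subset A$ is Tor-unital, and the ring $A_E/I_E$ is $K$-regular.
\end{cor}

\begin{proof}
Let $S$ be $A$ or $\cO_E$. For a Fatou function $u$ put $J_u=\bigcup_nu^{1/n}S$. If $u'$ is another one and $u'/u\in I_E$, then $u'^{1/n}/u^{1/n}\in I_E\cap\cO_E$ for all $n$, so $J_{u'}\subset J_u$. By Lemma~\ref{fatou}, the ideal $I_E\cap S$ is the directed union of the ideals $J_u$.

Each $J_u$ is flat and idempotent. Taking $S=A$, we see that $I_E$ is flat and idempotent, hence Tor-unital. Taking $S=\cO_E$, we see from Lemma~\ref{OE} and Proposition~\ref{roots} that $\cO_E/(I_E\cap\cO_E)$ is $K$-regular. Lemma~\ref{approx}(1), applied to a Fatou function, gives $A_E=\cO_E+I_E$. So this quotient is $A_E/I_E$.
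\end{proof}

\begin{proof}[Proof of Regularity Theorem B]
Let $n\in\Z$ and $x\in NK_n(A)$. The fraction field of $A$ is $K$-regular, so $x$ vanishes in $NK_n(A[1/g])$ for some non-zero $g\in A$. The zeros of $g$ on $\T$ form a closed set of measure zero. Let $E$ be this set together with one more point of $\T$.

By Lemma~\ref{approx}(2), $g$ is associated in $A_E$ to an element $s\in\cO_E$. The image $x'\in NK_n(A_E)$ of $x$ then vanishes in $NK_n(A_E[1/s])$. By Lemma~\ref{approx}(1) and Theorem~\ref{mv}(2), the pair $(x',0)$ comes from $NK_n(\cO_E)$. This group is zero by Lemma~\ref{OE}, so $x'=0$.

By the Rudin--Carleson theorem~\cite{Ru}, every continuous function on $E$ extends to an element of $A$. Thus $A/I_E\cong C(E)$, and this ring is $K$-regular by~\cite{CT}. Theorem~\ref{mv}(1) and Corollary~\ref{quot} give an exact sequence
$$0=NK_{n+1}(A_E/I_E)\to NK_n(A)\to NK_n(A_E)\oplus NK_n(C(E)).$$
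Therefore $x=0$. By Theorem~\ref{chww}, $A$ is $K$-regular.
\end{proof}

\subsection{Consequences}
The last assertion below is the Hochschild--Kostant--Rosenberg formula. Corti\~nas and Thom~\cite{CT} proved it for commutative $C^*$-algebras.

\begin{cor}
Let $R$ be $A(\D)$ or $H^\infty(X)$, where $X$ is a finite bordered Riemann surface.
\begin{enumerate}
\item The map $K_n(R)\to KH_n(R)$ is an isomorphism for all $n\in\Z$.
\item Every finitely generated projective module over $R[t_1,\dots,t_m]$ is stably free.
\item Every invertible matrix over $R[t_1,\dots,t_m]$ which equals $1$ at $t=0$ is stably a product of elementary matrices.
\item For every subfield $F\subset\C$, the algebraic Hochschild homology of $R$ is given by $HH_n(R/F)\cong\Omega^n_{R/F}$.
\end{enumerate}
\end{cor}

\begin{proof}
Assertions (1) and (3) are immediate from $K$-regularity. So is (2), because $K_0(R)=\Z$. For $H^\infty(X)$ this equality is part of Lemma~\ref{coh}. For $A(\D)$ it holds because the dilations $f(w)\mapsto f(rw)$ contract this Banach algebra to $\C$.

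For (4), Theorem~\ref{chww} shows that all $\cF^p_{R/\Q}$ are acyclic. By the triangles for $\cF$ induced by~\eqref{trans}, and induction on $k$ and $p$, so are all $\cF^p_{R/F}$ for $F=\Q(z_1,\dots,z_k)$ purely transcendental. For these fields $\LL^p_{R/F}$ is therefore concentrated in degree zero. This property passes to filtered unions of fields and to algebraic extensions, so it holds for every $F\subset\C$. It remains to recall that the Hochschild complex is $\bigoplus_p\LL^p_{R/F}[p]$.
\end{proof}

\end{document}
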